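\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Strictly ergodic aperiodic potentials without spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that strict ergodicity, aperiodicity and finite local complexity imply neither
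Cantor spectrum nor spectrum of measure zero. We construct strictly ergodic aperiodic
subshifts over finite alphabets whose discrete Schr\"odinger operators have a single
interval as their spectrum, and two-valued examples whose spectrum contains a long
interval. Moreover, any two local pieces with non-commuting transfer matrices, on the
lattice or in the continuum, can be arranged in a strictly ergodic aperiodic way so that
the spectrum has positive Lebesgue measure. In particular, the Schr\"odinger version of
Simon's subshift conjecture fails for strictly ergodic subshifts.
\end{abstract}

\section{Introduction}

Since the work on Fibonacci and Sturmian potentials \cite{Su,BIST}, Cantor spectrum of
Lebesgue measure zero has been regarded as the spectral signature of aperiodic order in
one dimension. The standard framework is that of a strictly ergodic (minimal and uniquely
ergodic) aperiodic subshift $X$ over a finite alphabet. One studies either
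\[(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+x(n)\psi(n)\quad\text{in }\ell_2(\Z),\]
or $-\Delta+\omega_x$ in $L_2(\R)$, where the measure $\omega_x$ is obtained by
concatenating finitely many pieces in the order given by $x\in X$.

In this framework the spectrum $\Sigma$ has two parts: the energies where the Lyapunov
exponent vanishes, and those where the transfer matrices are not uniform
\cite{Le,LSS}. Kotani theory shows that the first part has measure zero \cite{Ko,KLS}.
The second part is empty under Boshernitzan's condition. This is due to Damanik and
Lenz \cite{DL} on the lattice, and to Damanik, Fillman and Gorodetski \cite{DFG} and
Lenz, Seifert and Stollmann \cite{LSS} in the continuum; see \cite{BS} for metric graphs.
The general result \cite[Theorem 8.1]{LSS} takes uniformity as a hypothesis.

Is any such hypothesis needed? Simon conjectured, in the setting of CMV matrices, that
minimality and aperiodicity already force measure zero \cite[Conjecture 12.8.2]{Si}.
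Avila, Damanik and Zhang \cite{ADZ} disproved this and its Schr\"odinger version. Their
minimal subshifts are built from high powers of different words, and their theorem
provides neither unique ergodicity nor interior points of the spectrum. To our knowledge,
two questions have remained open: whether strict ergodicity restores measure zero, and
whether the spectrum of a minimal aperiodic subshift is at least a Cantor set. We answer
both in the negative.
\begin{itemize}
\item For every small $\beta>0$ there is a strictly ergodic aperiodic subshift over a
finite subset of $\R$ with $\Sigma=[-2-\beta,2+\beta]$ (Theorem \ref{thm:gapless}).
\item There are such subshifts over two letters $\{0,\lambda\}$ with
$\Sigma\supseteq[-2+\eps,2-\eps]$ (Theorem \ref{thm:two}).
\item For \emph{any} two pieces with non-commuting transfer matrices, discrete or
continuum, there is such a subshift whose spectrum has positive measure (Theorem
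\ref{thm:measure}). Thus uniformity cannot be dropped from \cite[Theorem 8.1]{LSS}.
\end{itemize}
The first two results use an arithmetic property of the lattice equation. We do not know
whether the spectrum of a strictly ergodic aperiodic continuum model can have interior
points.

The difficulty is as follows. At almost every energy the Lyapunov exponent is positive.
For such an energy to be in the spectrum, a direction decaying to the left has to match a
direction decaying to the right. Unique ergodicity demands that the sequences producing
these matches have the same statistics at all energies. We therefore work with sets of
statistically typical words, as in Grillenberger's construction \cite{Gr}, and show that
their sets of decaying directions are still so large that a comparatively short
connecting word brings them into contact.

On the lattice we prove that these sets have interior points. We use Bourgain's ideas of
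deducing smoothness of stationary measures from expansion in $\SL$ \cite{B12} and of
obtaining expansion from matrices that do not depend on the energy \cite{B14}. The
expansion theorem we quote is due to Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}.
The point we add is that smoothness survives any selection of words of small entropy
cost; this rests on a mixing estimate in the spirit of \cite{BG}. For arbitrary pieces we
follow \cite{ADZ} in preserving most elliptic energies at each step. To do so with typical
words we use Kaufman's proof of Marstrand's theorem \cite{Ka} scale by scale. Such
localization is familiar from \cite{HS}, and $L_1$ estimates of Littlewood--Paley pieces
are used for related purposes in \cite{ARW,JS}.

Section \ref{sec:sub} fixes the setting and describes a scheme for building strictly
ergodic subshifts. Section \ref{sec:reg} treats stationary measures and Section
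\ref{sec:con} connecting words. Spectra with interior are constructed in Section
\ref{sec:gapless}. Sections \ref{sec:res} and \ref{sec:pos}, which are independent of
Sections \ref{sec:reg}--\ref{sec:gapless}, deal with arbitrary pieces. Two auxiliary
results are proved in the appendix.

\section{Subshifts and transfer matrices}
\label{sec:sub}

In this section we introduce the operators and the combinatorial scheme.

Let $A$ be a finite alphabet. We write $|w|$ for the number of letters of a word $w$. For
a finite set $W$ of words, $W^*$ is the set of finite concatenations of words of $W$, and
$X(W)$ is the subshift of all shifts of bi-infinite concatenations.

In the \emph{discrete model}, $A\subseteq\R$, and the transfer matrix of a letter is
\[M_a(z)=\begin{pmatrix}z-a&-1\\1&0\end{pmatrix},\]
acting on $(\psi(n),\psi(n-1))$. In the \emph{continuum model}, each letter $a$ carries a
finite signed measure on an interval $[0,l_a)$, called its piece. The operator
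$H_x=-\Delta+\omega_x$ is defined as in \cite[Section 2]{LSS}, and $M_a(z)$ propagates
$(\psi,\psi'(\cdot-))$ across the piece. In both cases $M_{vw}=M_wM_v$. A matrix in $\SL$
is \emph{elliptic} if its trace lies in $(-2,2)$. Matrices act on the projective line
$\PP$, and the derivative of $M$ in the direction of a unit vector $v$ is $|Mv|^{-2}$. For
minimal $X$ the spectrum $\Sigma$ of $H_x$ does not depend on $x\in X$
\cite[Section 3]{LSS}.

We call a solution \emph{bounded} if its data at the boundaries of the letters are
bounded.

\begin{lemma}\label{lem:limit}
Let $X_0\supseteq X_1\supseteq\cdots$ be subshifts with minimal intersection $X$. Suppose
that for each $k$ there is $x\in X_k$ such that $H_x\psi=E\psi$ has a bounded solution
$\psi\neq0$. Then $E\in\Sigma$.
\end{lemma}

\begin{proof}
Shift and normalize so that the data have norm at most $1$ everywhere and at least $1/2$
at the origin. A subsequence converges to a bounded nonzero solution for some $x\in X$.
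Now apply Sch'nol's theorem (see \cite{BLS} for measures as potentials).
\end{proof}

\begin{definition}
A \emph{weighted set} $(Y,p)$ is a finite set of words with a positive probability vector.
Let $P$ be a word and $0<\delta<1/2$. Call $(y_1,\dots,y_N)\in Y^N$ balanced if each
$y\in Y$ occurs between $(1-\delta)p(y)N$ and $(1+\delta)p(y)N$ times. Let $N$ be so large
that $|P|\leq\delta N$ and that the balanced tuples have $p^N$-probability at least $1/2$.
The set of words $Py_1\cdots y_N$ with balanced $(y_i)$, weighted by the conditional
probability, is a \emph{$\delta$-refinement of $Y$ with prefix $P$}.
\end{definition}

Put $\delta_k=1/(k+3)$.

\begin{lemma}\label{lem:tower}
Let $W_k$ be finite sets of words, $Y_k\subseteq W_k$ weighted sets, and
$X=\bigcap_kX(W_k)$. Assume:
\begin{enumerate}
\item[(T1)] $Y_{k+1}$ is a $\delta_k$-refinement of $Y_k$ with a prefix $P_k\in W_k^*$ in
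which $yy'$ occurs for all $y,y'\in Y_k$.
\item[(T2)] Each word of $W_{k+1}$ is a concatenation of words of $W_k$, and those not in
$Y_k$ carry at most the fraction $2\delta_k$ of its letters.
\item[(T3)] Every word occurring in $X$ occurs in some $P_k$.
\end{enumerate}
Then $X$ is strictly ergodic, and every $P_k$ occurs in $X$.
\end{lemma}

\begin{proof}
The $X(W_k)$ decrease. Each word of $W_{k+2}$ contains a word of $Y_{k+1}$ and hence
$P_k$. So $P_k$ occurs with bounded gaps in all $x\in X$, and (T3) gives minimality.

Fix a word $v$. The minimal length in $Y_k$ tends to infinity. By (T1), the frequency of
$v$ in a word of $Y_{k+1}$ is therefore $c_k+o(1)$ as $k\to\infty$, where $c_k$ and the
error bound do not depend on the word. By (T2) the same holds for $W_{k+2}$. Hence every
invariant probability measure on $X$ gives the cylinder of $v$ the mass $\lim c_k$.
\end{proof}

\section{Regularity of stationary measures}
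\label{sec:reg}

In this section and the next two we consider the discrete model. We show that, for
suitable alphabets, all sufficiently rich weighted sets have stationary measures with
continuous densities.

Let $G=\PSL(2,\R)$ act on $L_2(G)$ by $(gF)(h)=F(g^{-1}h)$. Let $p_0$ be a positive
probability vector on $A$, extended multiplicatively to words, and put
$\pi_EF=\sum_ap_0(a)M_a(E)F$. Below, $\kappa>0$ is a small absolute constant determined in
the proof of Proposition \ref{prop:reg}.

\begin{definition}
We call $(A,p_0)$ \emph{smoothing} on a compact interval $I$ if there are $\tau,C>0$ such
that, for all $E\in I$, $F\in L_1(G)\cap L_2(G)$ and $n\geq1$,
\begin{gather}
\|\pi_E^2F\|_2^2\leq e^{-4\tau}\|F\|_2^2+C\|F\|_1^2,\label{eq:H1}\\
p_0\{w\in A^n;\ \|M_w(E)\|>e^{\kappa\tau n}\}\leq Ce^{-\tau n}.\label{eq:H2}
\end{gather}
A weighted set $(Y,p)$ is then \emph{admissible} if its words have a common length $n$ and
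$p(y)<e^{\kappa\tau n}p_0(y)$ for all $y\in Y$.
\end{definition}

Since the last inequality is strict, a refinement of an admissible set, with given prefix
and $\delta$, is admissible once $N$ is large.

\begin{proposition}\label{prop:reg}
Let $(A,p_0)$ be smoothing on $I$ and $(Y,p)$ admissible. For $E\in I$ there are unique
probability measures $\nu_\pm$ on $\PP$ with
\[\nu_-=\sum_yp(y)M_y(E)_*\nu_-,\qquad \nu_+=\sum_yp(y)M_y(E)^{-1}_*\nu_+.\]
They have densities $\rho_\pm(E,\xi)$ which are continuous on $I\times\PP$.
\end{proposition}

\begin{proof}
Exchanging the two coordinates conjugates $M_y^{-1}$ to the matrix of the reversed word,
and reversal preserves admissibility. So it suffices to treat a solution $\nu$ of the
first equation. Identify $\PP$ with $\R/2\pi\Z$. Let $\Delta_j$ be the projection onto the
Fourier modes $2^{j-1}\leq|m|<2^j$, with $\Delta_0$ the projection onto constants. We
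claim that, uniformly in $E$,
\begin{equation}\label{eq:decay}
\|\Delta_j\nu\|_2\leq C2^{-j}.
\end{equation}

\emph{Step 1: matrix coefficients.} For $f,h\in L_2(\PP)$ with $h=\Delta_jh$, $j\geq1$, and
$Q\geq1$ we show
\begin{equation}\label{eq:mix}
\int_{\|g\|^2\leq Q}|\langle g_*f,h\rangle|^2\,dg\leq CQ^22^{-2j/3}\|f\|_2^2\|h\|_2^2,
\end{equation}
where $g_*$ is the push-forward of densities. Write $g=k_1a_tk_2$ with rotations $k_i$ and
$a_t$ diagonal, $\|a_t\|^2=e^t$. Haar measure is $\sinh t\,dk_1\,dt\,dk_2$. By Parseval's
identity, the integral over $k_1,k_2$ is a constant multiple of
\[\sum_{m,n}|\hat h(m)|^2|\hat f(n)|^2|c_{mn}(t)|^2,\qquad
c_{mn}(t)=\int e^{ima_t(\xi)-in\xi}\,d\xi .\]
We have $a_t'(\xi)=(\cosh t+\sinh t\cos\xi)^{-1}$, so
$|a_t''(\xi)|\geq Q^{-2}\sinh t\,|\sin\xi|$. Apply van der Corput's lemma where
$|\sin\xi|\geq\eta$ and optimize in $\eta$. This gives
$|c_{mn}(t)|\leq C(Q^2/(|m|\sinh t))^{1/3}$, and \eqref{eq:mix} follows by integration.

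\emph{Step 2: a gain at frequency $2^j$.} Let $n$ be the least multiple of the word length
of $Y$ with $e^{\tau n}\geq2^{3j}$, and put $Q=e^{2\kappa\tau n}\leq C2^{6\kappa j}$. Let
$\sigma$ be the law of $M_w(E)$, where $w$ is a concatenation of independent words of $Y$
of total length $n$. Let $\sigma'$ be its restriction to $\{\|g\|^2\leq Q\}$ and put
$\mathcal Lf=\int g_*f\,d\sigma'(g)$. By admissibility and \eqref{eq:H2},
$\sigma-\sigma'$ has mass at most $C2^{-2j}$. Stationarity therefore gives
\begin{equation}\label{eq:tail}
\|\Delta_j(\nu-\mathcal L\nu)\|_2\leq C2^{-j}.
\end{equation}
Let $F$ be the $L_1$-normalized indicator of the ball of radius $2^{-2j}$ about $1\in G$,
so that $\|F\|_2\leq C2^{3j}$. Iterating \eqref{eq:H1} gives $\|\pi_E^nF\|_2\leq C$. Since
$0\leq\sigma'*F\leq e^{\kappa\tau n}\pi_E^nF$, we obtain
$\|\sigma'*F\|_2\leq C2^{3\kappa j}$.

Replacing $\sigma'$ by $\sigma'*F$ changes $\langle\mathcal Lf,h\rangle$ by at most
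$CQ2^{-2j}\|f\|_1\|h'\|_\infty$, and $\|h'\|_\infty\leq C2^{3j/2}\|h\|_2$. So the
Cauchy--Schwarz inequality and \eqref{eq:mix} yield, for small $\kappa$,
\[\|\Delta_j\mathcal L\|_{2\to2}\leq C2^{3\kappa j}Q2^{-j/3}\leq C2^{-j/4}.\]

\emph{Step 3: iteration.} By the chain rule and duality, $g_*$ has norm at most $CQ^{C_0}$
on the Sobolev spaces of orders $\pm2$ if $\|g\|^2\leq Q$, with $C_0$ absolute. Hence
$\|\Delta_j\mathcal L\Delta_i\|\leq CQ^{C_0}4^{-|i-j|}$. Suppose that
$\|\Delta_i\nu\|_2\leq C2^{-si}$ for all $i$, where $|s|\leq1$. This is true for $s=-1/2$.
Then
\[\|\Delta_j\mathcal L\nu\|_2\leq C2^{-sj}\sum_{l\geq0}2^l\min\{2^{-j/4},Q^{C_0}4^{-l}\}
\leq C2^{-sj}2^{-j/8}Q^{C_0/2}\leq C2^{-(s+1/10)j},\]
provided $\kappa$ is small. With \eqref{eq:tail}, finitely many repetitions prove
\eqref{eq:decay}.

\emph{Step 4: uniqueness and continuity.} By \eqref{eq:decay},
$\|\Delta_j\nu\|_\infty\leq C2^{-j/2}$. So every stationary measure has a continuous
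density, and no nonempty finite subset of $\PP$ is invariant. If the $M_y(E)$ generate an
unbounded group, uniqueness is Furstenberg's theorem \cite[Chapter II]{BL}. Otherwise they
are simultaneously conjugate to rotations generating a dense subgroup, and uniqueness
follows by taking Fourier coefficients. Uniqueness implies weak continuity in $E$. Thus
$\sum_j\Delta_j\nu$ is a uniformly convergent series of continuous functions on
$I\times\PP$.
\end{proof}

To find smoothing alphabets we use the following case of the restricted spectral gap
theorem.

\begin{theorem}[{\cite[Theorem B]{BISG}}]\label{thm:BISG}
Let $B\subseteq G$ be compact with nonempty interior and let $U$ be a neighborhood of $1$.
There are a finite symmetric set $T\subseteq U\cap\PSL(2,\Q)$ and a finite-dimensional
subspace $V\subseteq L_2(B)$ such that
$\bigl\||T|^{-1}\sum_{g\in T}gF\bigr\|_2\leq\frac12\|F\|_2$ for all $F\in L_2(B)\ominus V$.
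\end{theorem}

Put $u(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and
$l(t)=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:nash}
For every $\eta>0$ there are $C$ and a finitely supported probability measure $m_\eta$ on
$\Q\cap(-\eta,\eta)$ such that
\[\|F\|_2^2\leq128\int\bigl(\|u(t)F-F\|_2^2+\|l(t)F-F\|_2^2\bigr)\,dm_\eta(t)+C\|F\|_1^2
\qquad(F\in L_1(G)\cap L_2(G)).\]
\end{lemma}

\begin{proof}
Choose a continuous $\chi$ supported in $B$ with $\|\chi\|_2=1$. Take $U$ so small that
$\|g\chi-\chi\|_2^2\leq1/8$ for $g\in U$, and let
$\mathcal E(F)=|T|^{-1}\sum_{g\in T}\|gF-F\|_2^2$. Approximating a basis of $V$ by bounded
functions, we see that the projection of $F$ onto $V$ has norm at most
$\frac18\|F\|_2+C\|F\|_1$. So Theorem \ref{thm:BISG} gives
$\mathcal E(F)\geq\frac12\|F\|_2^2-C\|F\|_1^2$ if $F$ is supported in $B$, or in a right
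translate of $B$. Apply this to $\chi(\cdot\,h)F$ and integrate over $h\in G$. We get
\[2\mathcal E(F)+\tfrac14\|F\|_2^2\geq\tfrac12\|F\|_2^2-C\|F\|_1^2,\]
where Minkowski's inequality was used for the last term. Thus
$\|F\|_2^2\leq8\mathcal E(F)+C\|F\|_1^2$ for all $F$.

Fix a nonzero rational $t_4\in(-\eta,\eta)$. A matrix $(g_{ij})\in\SL$ with $g_{21}\neq0$
equals $u(t_1)l(t_2)u(t_3)$, where $t_2=g_{21}$, $t_1=(g_{11}-1)/t_2$ and
$t_3=(g_{22}-1)/t_2$. Apply this to $g\,l(-t_4)$. If $U$ is small, each $g\in T$ is thereby
written as $u(t_1)l(t_2)u(t_3)l(t_4)$ with $t_i\in\Q\cap(-\eta,\eta)$. Let $m_\eta$ be the
law of $t_i$ for uniformly chosen $g$ and $i$. By the triangle inequality, $\mathcal E(F)$
is at most $16$ times the integral in the statement.
\end{proof}

\begin{lemma}\label{lem:alph}
\begin{enumerate}
\item[(a)] There is $c_0>0$ such that $(A,p_0)$ is smoothing on $[-2-c_0,2+c_0]$ whenever
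$A\subseteq[-c_0,c_0]$, $p_0(0)\geq1/4$, and $p_0\geq m_\eta/4$ for some $\eta$.
\item[(b)] For $\eps>0$ there is an integer $q_0\geq1$ such that $\{0,1/q\}$ with equal
weights is smoothing on $[-2+\eps,2-\eps]$ for every positive multiple $q$ of $q_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As in \cite{B14}, we use $M_a=u(-a)M_0=M_0l(a)$. It gives $\pi_E^2=M_0\mathsf L\mathsf UM_0$
with $\mathsf U=\sum p_0(a)u(-a)$ and $\mathsf L=\sum p_0(a)l(a)$. So it suffices to prove
\eqref{eq:H1} for $\mathsf L\mathsf U$, which does not depend on $E$. If $p_0(0)\geq1/4$,
then
\[\|F\|_2^2-\|\mathsf UF\|_2^2=\tfrac12\sum_{a,a'}p_0(a)p_0(a')\|u(a-a')F-F\|_2^2
\geq\tfrac14\sum_ap_0(a)\|u(a)F-F\|_2^2,\]
and the right side is at least $\frac14\|\mathsf UF-F\|_2^2$. Combining this with the same
estimate for $\mathsf L$ and the function $\mathsf UF$, we find
\begin{equation}\label{eq:var}
\sum_ap_0(a)\bigl(\|u(a)F-F\|_2^2+\|l(a)F-F\|_2^2\bigr)
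\leq36\bigl(\|F\|_2^2-\|\mathsf L\mathsf UF\|_2^2\bigr).
\end{equation}

(a) Lemma \ref{lem:nash} and \eqref{eq:var} give \eqref{eq:H1} with an absolute $\tau$.
Since $\|M_0(E)^n\|\leq Cn$ for $|E|\leq2$, there is $n_0$ with
$\|M_0(E)^{n_0}\|<e^{\kappa\tau n_0/2}$ on $[-2,2]$. For small $c_0$ this bound persists for
all words of length $n_0$ and $|E|\leq2+c_0$. Then the set in \eqref{eq:H2} is empty for
large $n$.

(b) Let $q_0$ be a common denominator of the support of $m_\eta$ and $\lambda=1/q$. Since
$m_\eta\neq\delta_0$, we have $\lambda<\eta$. For $t\in\spt m_\eta$,
$\|u(t)F-F\|_2\leq(\eta/\lambda)\|u(\lambda)F-F\|_2$, and likewise for $l$. So
\eqref{eq:H1} holds with $\tau=c\lambda^2/\eta^2$, where $c$ is absolute.

Let $\eta<\eps$. For $|E|\leq2-\eps$ the mean $M_{\lambda/2}(E)$ of the two matrices is an
isometry for a Euclidean norm that is uniformly equivalent to the standard one. In this
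norm Taylor's formula gives $\Ex|M_av|^{2/\kappa}\leq(1+C_\eps\lambda^2)|v|^{2/\kappa}$, as
the linear term has mean zero. By Markov's inequality the left side of \eqref{eq:H2} is at
most $C\exp(C_\eps\lambda^2n-2\tau n)$. It remains to choose $\eta$ with
$c/\eta^2\geq C_\eps$.
\end{proof}

\section{Connecting words}
\label{sec:con}

Throughout this section $(A,p_0)$ is smoothing on $I$, and $E\in I$. For admissible $Y$ let
$O_\pm(Y,E)$ be the nonempty open set where $\rho_\pm(E,\cdot)>0$.

\begin{definition}
A word $w$ \emph{connects $Y$ at $E$} if $M_w(E)O_-(Y,E)\cap O_+(Y,E)\neq\varnothing$.
\end{definition}

By Proposition \ref{prop:reg}, this is an open condition on $E\in I$.

\begin{lemma}\label{lem:bounded}
Let $w$ connect $Y$ at $E$. Then there is a sequence $x=\cdots y_{-2}y_{-1}wy_1y_2\cdots$
with $y_i\in Y$ such that $H_x\psi=E\psi$ has a bounded solution $\psi\neq0$, and such that
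every word $y_{-n}\cdots w\cdots y_n$ connects $Y$ at $E$.
\end{lemma}

\begin{proof}
For $v\in\R^2\setminus\{0\}$ put $r_\pm(v)=|v|^{-2}\rho_\pm(E,[v])$. Stationarity says that
$r_\pm(v)=\sum_yp(y)r_\pm(M_y^{\pm1}v)$. Take $v$ with $r_-(v)>0$ and $r_+(M_wv)>0$. We can
choose $y_1,y_2,\dots$ successively so that $r_+$ does not decrease along the forward orbit
of $M_wv$. As $\rho_+$ is bounded, so is this orbit. Its directions stay in $O_+$. The
left side is handled in the same way with $r_-$.
\end{proof}

The next lemma is the key to the construction: a connection is inherited by any other
admissible set.

\begin{lemma}\label{lem:inherit}
Let $Y,Y'$ be admissible and let $w$ connect $Y$ at $E$. Then there are arbitrarily long
$y_\pm\in Y^*$ such that $y_-wy_+$ connects $Y'$ at $E$.
\end{lemma}

\begin{proof}
Fix $n$, and let $O_\pm'$ be the union of the open sets $M_y^{\mp1}O_\pm(Y',E)$ over all
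$y\in Y^*$ with $|y|\geq n$. The closure of $O_\pm'$ is invariant under all $M_y^{\mp1}$,
$y\in Y$, so it carries a stationary measure. By uniqueness it contains $O_\pm(Y,E)$. Hence
the open sets $M_wO_-'$ and $O_+'$ are both dense in the nonempty open set
$M_wO_-(Y,E)\cap O_+(Y,E)$, and so they meet.
\end{proof}

\section{Spectra without gaps}
\label{sec:gapless}

We first produce an interval in the spectrum. Afterwards we control the edges.

\begin{theorem}\label{thm:two}
Let $0<\eps<2$ and $\lambda=1/q$, with $q$ as in Lemma \ref{lem:alph}(b). Then there is a
strictly ergodic aperiodic subshift $X\subseteq\{0,\lambda\}^\Z$ with
$[-2+\eps,2-\eps]\subseteq\Sigma$.
\end{theorem}

\begin{proof}
Put $I=[-2+\eps,2-\eps]$. We construct admissible sets $Y_k$ and finite sets $U_k$ such
that, for each $E\in I$, some word of $U_k$ connects $Y_k$ at $E$. We set
$W_k=Y_k\cup U_k$.

Let $Y_0=U_0=\{0,\lambda\}$, with equal weights. Both letters have elliptic matrices, and
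the inverse of an elliptic matrix is a limit of its positive powers. So $\spt\nu_-$ is
invariant under the inverses too, and contains $\spt\nu_+$. Since $M_0O_-$ is dense in
$\spt\nu_-$, it meets $O_+$. Thus the letter $0$ connects $Y_0$ at each $E\in I$.

Given stage $k$, let $P_k$ be the concatenation of all $yy'$ with $y,y'\in Y_k$, followed by
all words of $U_k$. Let $Y_{k+1}$ be an admissible $\delta_k$-refinement of $Y_k$ with
prefix $P_k$. For $E\in I$, Lemma \ref{lem:inherit} gives a word $y_-wy_+$ that connects
$Y_{k+1}$ at $E$, with $w\in U_k$ and with nonempty $y_\pm\in Y_k^*$ as long as (T2)
requires. By openness and compactness, finitely many of these words serve all $E\in I$.
They form $U_{k+1}$.

Conditions (T1) and (T2) hold. Every word of $W_{k+1}$ begins and ends with a word of
$Y_k$. So, for large $k$, a given word occurring in $X$ occurs in a word of $W_{k+1}$ or in
some $yy'$ with $y,y'\in Y_k$. This proves (T3), and $X$ is strictly ergodic. Each $Y_k$
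contains two words $y\neq y'$ of equal length, and both $yy$ and $yy'$ occur in $X$. As
these words become arbitrarily long, $X$ is aperiodic. Finally, $I\subseteq\Sigma$ by
Lemmas \ref{lem:bounded} and \ref{lem:limit}.
\end{proof}

To exclude spectrum outside a given interval we use Neumann bracketing. For a word
$w=w_1\cdots w_n$ let $t(w)$ be the largest eigenvalue of the quadratic form
\[q_w(\psi)=\sum_{i=1}^nw_i\psi(i)^2-\sum_{i=1}^{n-1}(\psi(i+1)-\psi(i))^2\qquad(\psi\in\R^n).\]
Then $t(vw)\leq\max\{t(v),t(w)\}$. Let $\theta(w)=\max\{t(w),t(-w)\}$, where $-w$ has the
letters $-w_i$.

Fix $\beta>0$. We call $w$ \emph{good} if $\theta(w)<\beta$. Letters in $(-\beta,\beta)$ are
good, and so are concatenations of good words. A \emph{positive well} is a word $z_-az_+$
with a letter $a>0$ and with \emph{sides} $z_\pm$ that are good or empty. Negative wells
have $a<0$. The substitution $\psi(n)\mapsto(-1)^n\psi(n)$ conjugates $H_x$ to $-H_{-x}$,
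so statements about positive wells have negative counterparts.

\begin{lemma}\label{lem:well}
Let a positive well $w$ connect $Y$ at $E$. Assume that $\theta(z)\leq\theta_0$ for the
sides of $w$ and for all $z\in Y$, and that $2+\theta_0<E<2+\beta$. Then some good word in
$Y^*wY^*$ connects $Y$ at $E$.
\end{lemma}

\begin{proof}
Take $x$ and $\psi$ from Lemma \ref{lem:bounded} and let
$w^{(n)}=y_{-n}\cdots w\cdots y_n$. The half-line operators on both sides of the letter $a$
are bounded above by $2+\theta_0<E$. So they have square summable solutions at $E$. By
constancy of the Wronskian, the bounded solution $\psi$ is proportional to these, and
$\psi\in\ell_2(\Z)$. Restricting $\psi$, we see that $q_{w^{(n)}}$ has an eigenvalue tending
to $E-2$ as $n\to\infty$.

On functions vanishing at the site of $a$, this form is bounded above by $\theta_0$. It
therefore has at most one eigenvalue above $\theta_0$, and $t(w^{(n)})\to E-2<\beta$. Also
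$t(-w^{(n)})<\beta$, because $-a<0$. So $w^{(n)}$ is good for large $n$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:gapless}
For every sufficiently small $\beta>0$ there are a finite set
$A\subseteq[-5\sqrt\beta,5\sqrt\beta]$ and a strictly ergodic aperiodic subshift
$X\subseteq A^\Z$ such that
\[\sigma(H_x)=[-2-\beta,2+\beta]\qquad(x\in X).\]
\end{theorem}

\begin{proof}
Put $E_*=2+\beta$ and $I=[-E_*,E_*]$, and assume $5\sqrt\beta\leq c_0$.

\emph{The alphabet.} Let $p=\frac12(\delta_0+m_{\beta/2})$, where $\delta_0$ here denotes
the point mass at $0$, and let $Y_0$ be its support. By Lemma \ref{lem:alph}(a), $(Y_0,p)$
is smoothing on $I$. So the sets $O_\pm(Y_0,E)$ are defined and depend on $E$ in the open
way used above. The definition of connecting makes sense for words with arbitrary real
letters.

In the coordinate $\xi=\psi(n)/\psi(n-1)$, $M_a(E)$ is the map $\xi\mapsto E-a-1/\xi$. For
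$E=E_*$ and $a\in Y_0$ it preserves $J=[1,1+2\sqrt\beta]$. Hence $O_-\subseteq J$, and by
reversal $O_+\subseteq1/J$. Pick $\xi_\pm\in O_\pm$. The letter
$w_0^+=E_*-\xi_+-1/\xi_-\in[\beta,5\sqrt\beta]$ maps $\xi_-$ to $\xi_+$. It is a positive
well connecting $Y_0$ at $E_*$, and hence at nearby energies. In the same way we find a
negative well $w_0^-$ for $-E_*$.

If $|E|<E_*$, there is $a\in(-\beta,\beta)$ such that $M_a(E)$ is elliptic of infinite
order. Then one of the good words $a^n$ connects $Y_0$ at $E$. By compactness, a finite set
$U_0$ of such words gives the following property for $k=0$.
\begin{enumerate}
\item[($*$)] The words of $Y_k\cup U_k$ are good, and $w_k^\pm$ is a well of sign $\pm$
connecting $Y_k$ at $\pm E_*$. Let $\theta_k<\beta$ be the maximum of $\theta$ over $Y_k$
and the sides of $w_k^\pm$. For each $E\in I$, either a word of $U_k$ connects $Y_k$ at
$E$, or, for one choice of sign, $\pm E>2+\theta_k$ and $w_k^\pm$ connects $Y_k$ at $E$.
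\end{enumerate}
Let $A$ consist of all letters used so far. Let $p_0$ be a convex combination of $p$ and
the uniform distribution on $A$, with a very small weight on the latter. Then $(A,p_0)$ is
smoothing on $I$ with an absolute $\tau$, and $(Y_0,p)$ is admissible.

\emph{The induction.} Suppose that $Y_k$ is admissible and ($*$) holds. Put
$W_k=Y_k\cup U_k\cup\{w_k^+,w_k^-\}$. Define $P_k$ and $Y_{k+1}$ from $Y_k$ and $U_k$ as in
the proof of Theorem \ref{thm:two}. The wells are not used here, so $P_k$ and the words of
$Y_{k+1}$ are good.

Lemma \ref{lem:inherit} extends $w_k^\pm$ by words of $Y_k^*$ to wells $w_{k+1}^\pm$
connecting $Y_{k+1}$ at $\pm E_*$. They also connect on neighborhoods of $\pm E_*$ in $I$,
which we take inside $\{|E|>2+\theta_{k+1}\}$. If $|E|<E_*$, then by ($*$) and Lemma
\ref{lem:well} a good word in $U_k$ or in $Y_k^*w_k^\pm Y_k^*$ connects $Y_k$ at $E$. Lemma
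\ref{lem:inherit} extends it to a good word connecting $Y_{k+1}$ at $E$. Finitely many of
these words serve all $E$ outside the two neighborhoods, and we put them into $U_{k+1}$.
For each sign we add one more such word that contains $w_k^\pm$, obtained from an energy
close to $\pm E_*$. All extensions are taken nonempty on both sides and long enough for
(T2). Now ($*$) holds for $k+1$.

\emph{Conclusion.} The wells $w_k^\pm$ occur in $P_{k+1}$. Hence (T3), strict ergodicity,
aperiodicity and $I\subseteq\Sigma$ follow exactly as for Theorem \ref{thm:two}.

Let $x\in X$ and let $\psi$ be real and finitely supported. By (T3), the restriction of $x$
to an interval containing $\spt\psi$ and its neighboring sites occurs in some $P_k$. Since
$P_k$ is good, $\langle H_x\psi,\psi\rangle=2\|\psi\|^2+q_{P_k}(\psi)\leq E_*\|\psi\|^2$.
Likewise $H_{-x}\leq E_*$, that is, $H_x\geq-E_*$. Thus $\Sigma=I$.
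\end{proof}

\begin{remark}
The value $\beta=0$ is impossible, since $\sigma(H_x)\subseteq[-2,2]$ forces $x=0$
\cite{KS}.
\end{remark}

\section{Resonant words}
\label{sec:res}

We now allow arbitrary discrete or continuum models. In this section we show that, for
almost every energy, words with elliptic matrices can be formed almost entirely from a
prescribed set.

Let $\Gamma_w(E)$ be the quadratic form that assigns to initial data $v$ the squared $L_2$
(or $\ell_2$) norm of the corresponding solution over $w$. Put $D_w(E)=\|\Gamma_w(E)\|$. We
have $\Gamma_{vw}=\Gamma_v+M_v^T\Gamma_wM_v$, and $\Gamma_w$ is positive definite if
$|w|\geq2$. Locally uniformly in the energy, $M_w$, $M_w'$ and $D_w$ are bounded by
$C^{|w|}$. Variation of constants and Gronwall's lemma give the standard relations
\begin{equation}\label{eq:gram}
\Bigl|\frac d{dE}\arg M_w(E)v\Bigr|=\frac{\Gamma_w(E)(v)}{|M_w(E)v|^2},\qquad
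\|M_w(E)^{-1}M_w(z)\|\leq e^{2|z-E|D_w(E)}\quad(z\in\mathbb C).
\end{equation}

\begin{definition}
A finite set $W$ of words is \emph{dense at $E$} if $\{M_w(E);\ w\in W^*\}$ is dense in
$\SL$. A weighted set $Y$ is \emph{spreading at $E$} if, for some $N$ and both signs,
\[\sup_{|v|=1}\Ex\,|M_{y_1\cdots y_N}(E)^{\pm1}v|^{-3/2}<1,\]
where the $y_i\in Y$ are chosen independently.
\end{definition}

Spreading is an open condition. By submultiplicativity, it implies that the supremum decays
exponentially in $N$, locally uniformly in $E$.

We call a probability measure on $[0,1]$ \emph{regular} if there is $C$ such that, for each
$0<r\leq1$, it is a finite convex combination of probability measures $\mu_i$ that are
supported in intervals of length $r$ and satisfy $\mu_i(J)\leq C(|J|/r)^{2/3}$ for all
intervals $J$.

\begin{lemma}\label{lem:blocks}
Let $W$ be dense and $Y$ spreading at $E_0$, and let $\delta>0$. For each sign there are an
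arc $\Lambda_\pm\subseteq\PP$, identified projectively with $[0,1]$, and a finite set
$Z_\pm\subseteq(Y\cup W)^*$ with the following properties.
\begin{enumerate}
\item[(a)] In each word of $Z_\pm$, the words from $Y$ carry all but the fraction $\delta$
of the letters.
\item[(b)] For $E$ near $E_0$, the maps $M_z(E)^{\mp1}$, $z\in Z_\pm$, are contractions of
$\Lambda_\pm$ into its interior with disjoint images. Their limit set $K_\pm(E)$ carries a
regular measure, with a constant independent of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the sign $+$; for the other one pass to inverses. Let $y$ be a concatenation of
$N$ independent words of $Y$, with $N$ large, and let $s(y)$ be the most contracted
direction of $M_y=M_y(E_0)$. The Lyapunov exponent $L$ is positive by Jensen's inequality.
Discarding words of total probability at most $1/2$, we may assume
$e^{0.99LN}\leq\|M_y\|\leq e^{1.01LN}$.

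Put $r=e^{-1.96LN}$. If $s(y)$ is within $r$ of the direction of a unit vector $v$, then
$|M_yv|\leq2e^{-0.95LN}$. By spreading, this has probability at most $e^{-1.4LN}$. So there
are at least $\frac12e^{1.4LN}$ words whose directions $s(y)$ are $r$-separated.

Divide $\PP$ into $100$ equal arcs. We keep a fixed proportion of these words such that
all $s(y)$ lie in one arc and all most contracted directions of $M_y^{-1}$ lie in a second
arc. Let $\Lambda_+$ be the first arc, tripled. Choose $d\in W^*$, of length bounded
independently of $N$, such that $M_d^{-1}\Lambda_+$ has distance at least $1/10$ from the
second arc. Let $Z_+$ consist of the words $yd$. Then (a) holds for large $N$.

On $\Lambda_+$, the map $M_{yd}^{-1}$ has derivative comparable to $\|M_y\|^{-2}$, and its
image lies within $C\|M_y\|^{-2}\ll r$ of $s(y)$. So we have contractions with disjoint
images, with derivatives at least $r_0=ce^{-2.02LN}$, and their number exceeds
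$r_0^{-2/3}$. Now fix $N$; all this persists for $E$ near $E_0$. An interval of length
$c'r_0^j$ meets at most one cylinder of generation $j$. Hence the uniform Bernoulli measure
gives mass at most $C|J|^{2/3}$ to any interval $J$. Decomposing it into maximal cylinders
of diameter at most a given number, and using bounded distortion, we obtain regularity.
\end{proof}

\begin{proposition}\label{prop:res}
Let $W$ be dense and $Y\subseteq W^*$ spreading at $E_0$, and let $\delta>0$. For almost
every $E$ in a neighborhood $V$ of $E_0$ there is $w\in(Y\cup W)^*$ such that $M_w(E)$ is
elliptic and the words from $Y$ carry all but the fraction $2\delta$ of the letters of $w$.
\end{proposition}

\begin{proof}
Choose a bounded open $V$ on which Lemmas \ref{lem:blocks} and \ref{lem:SK} apply.
Constants below are uniform on $V$. For $w\in W^*$, consider its factorizations into words
of $Z_+\cup Z_-\cup W$, and let $\ell(w)$ be the least possible number of letters in the
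factors from $W$. Define the open sets
\[S(t,D)=\{E\in V;\ \exists\,w\in W^*\colon M_w(E)\text{ elliptic},\ \|M_w(E)\|<2,\
D_w(E)>D,\ \ell(w)<t\log D_w(E)\}\]
and $S(t)=\bigcap_DS(t,D)$. Since $\log D_w\leq C|w|$, it suffices to show that $S(t)$ has
full measure in $V$ for every $t>0$.

For large $t$ we have $S(t)=V$. Indeed, take $z\in Z_+$. Then $D_{z^m}$ grows exponentially
in $m$, and by Lemma \ref{lem:SK} we can append $O(m)$ letters to $z^m$ so that the matrix
becomes elliptic of norm less than $2$.

We will find $c_1>0$, independent of $t$, such that each set $S(t/(1+c_1/4),D_0)$ has
positive upper density at every point of $S(t)$. By Lebesgue's density theorem,
$S(t)\setminus S(t/(1+c_1/4))$ is then a null set, and iteration completes the proof.

Let $E\in S(t)$, and take a corresponding word $w$ with $D=D_w(E)$ very large. Put
$n=\lfloor c_1\log D\rfloor$ and $g(s)=M_w(E+s/D)$. By \eqref{eq:gram}, $g$ is bounded on
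the complex disc $|s|\leq2$, so its derivatives are bounded for $|s|\leq1$. Let $\xi_0$ be
a top eigendirection of $\Gamma_w(E)$. At $(s,\xi)=(0,\xi_0)$, both partial derivatives of
$g(s)\xi$ have modulus at least $1/4$. So, for $(\xi,\zeta)$ in a neighborhood of fixed size
of $(\xi_0,g(0)\xi_0)$, the equation $g(s)\xi=\zeta$ has a solution
$s=s(\xi,\zeta)\in(-\frac12,\frac12)$. This function is bounded in $C^2$, and both its
partial derivatives are bounded away from zero.

Choose $B_\pm\in\SL$ mapping $0\in\Lambda_-$ to $\xi_0$ and $0\in\Lambda_+$ to $g(0)\xi_0$,
respectively. Precomposing them with a small fixed dilation, we arrange that they are
bounded and that $F(x,y)=s(B_-x,B_+y)$ satisfies the assumptions of Lemma \ref{lem:image}
with uniform constants. By Lemma \ref{lem:SK}, there are words $d_-$ and $d_\sigma$
($1\leq\sigma\leq2$) in $W^*$, of length at most $C\sqrt n$, such that
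\[F_\sigma(x,y)=s\bigl(M_{d_-}(E)x,\ M_{d_\sigma}(E)^{-1}y\bigr)\]
is within $n^{-36}$ of $F(x,\sigma y)$ in $C^1$. By Lemma \ref{lem:image}, for some $\sigma$
the $2^{-n}$-neighborhood $\mathcal N$ of $F_\sigma(K_-(E)\times K_+(E))$ has measure at
least $c$.

Let $s\in\mathcal N$, say $|s-s_0|\leq2^{-n}$ with $s_0=F_\sigma(x,y)$. Choose
$z_\pm\in Z_\pm^*$ such that $M_{z_-}(E)\Lambda_-$ and $M_{z_+}(E)^{-1}\Lambda_+$ are
cylinders of length comparable to $2^{-n}$ containing $x$ and $y$, respectively. Then
$|z_\pm|\leq Cn$, and $\|M_{z_\pm}(E)\|^2\asymp2^n$ by bounded distortion. Consider
\[R(s)=M_{d_\sigma z_+}(E)\,g(s)\,M_{z_-d_-}(E).\]
Since $M_{d_\sigma}g(s_0)M_{d_-}$ is bounded and sends $x$ to $y$, the derivative of
$R(s_0)$ is comparable to $1$ on an arc of fixed length about $M_{z_-}^{-1}x$. Hence
$\|R(s_0)\|\leq C$, and $\|R(s)-R(s_0)\|\leq C2^n|s-s_0|\leq C$.

Put $w'=z_-d_-wd_\sigma z_+$ and $E'=E+s/D$. Replacing $E$ by $E'$ in the outer factors of
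$R(s)$ changes them, and the product, by at most $C^n/D$. This tends to zero if $c_1$ is
small. So $\|M_{w'}(E')\|\leq C$. Furthermore, $M_{z_-d_-}(E')$ maps some unit vector to a
vector of squared length at least $c2^n$ with direction near $\xi_0$. There
$\Gamma_w(E')\geq cD$ on unit vectors, by \eqref{eq:gram} and the lower bound for the
$s$-derivative of $g(s)\xi$. Thus
\[D_{w'}(E')\geq c2^nD\geq D^{1+c_1/2},\qquad\ell(w')\leq t\log D+C\sqrt n.\]
Appending a word of bounded length makes the matrix elliptic of norm less than $2$ and does
not decrease $D_{w'}$. For large $D$ we conclude that
$E+\mathcal N/D\subseteq S(t/(1+c_1/4),D_0)$. As $\mathcal N\subseteq[-1,1]$, this is the
required density bound.
\end{proof}

\section{Spectra of positive measure}
\label{sec:pos}

In this section we apply Proposition \ref{prop:res} to an arbitrary pair of pieces. Let
$H_a$ be the periodic operator built from the letter $a$ alone.

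\begin{theorem}\label{thm:measure}
In the discrete or the continuum model, let $a,b$ be letters such that $M_a(z)$ and $M_b(z)$
fail to commute for some $z$. Let $K\subseteq\sigma(H_a)$ be compact and $\eps>0$. Then
there is a strictly ergodic subshift $X\subseteq\{a,b\}^\Z$, all of whose potentials are
aperiodic, such that $K\setminus\Sigma$ has Lebesgue measure less than $\eps$.
\end{theorem}

\begin{proof}
We begin with two observations. First, the trace of a nonempty word is a nonconstant entire
function. So, apart from countably many energies, every elliptic $M_w(E)$ has infinite
order. Second, a closed subsemigroup of $\SL$ that contains $\mathrm{SO}(2)$ and some
$g\notin\mathrm{SO}(2)$ contains $g^{-1}\in\mathrm{SO}(2)g\,\mathrm{SO}(2)$. It is therefore
all of $\SL$, since $\mathrm{SO}(2)$ is a maximal subgroup.

We construct $Y_k\subseteq W_k$ and compact sets $K\supseteq K_0\supseteq K_1\supseteq\cdots$
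such that $W_k$ is dense and $Y_k$ is spreading at every $E\in K_k$. The measure lost in
passing to $K_k$ will be less than $2^{-k-1}\eps$.

For almost every $E\in K$, $M_a$ is elliptic of infinite order and does not commute with
$M_b$. Then $\{a,b\}$ is dense at $E$. In a basis in which $M_a$ is a rotation, $|M_b^{\pm1}v|^{-2}$ is nonconstant on the unit circle and has mean $1$. By Jensen's
inequality, $|M_b^{\pm1}v|^{-3/2}$ has mean less than $1$. By uniform equidistribution,
$Y_0=\{a^iba^j;\ 1\leq i,j\leq m\}$ with equal weights is spreading at $E$ for all
$m\geq m(E)$. So we can fix $m$ and $K_0$ as required, with $W_0=Y_0\cup\{a,b\}$.

Given stage $k$, let $P_k$ be the concatenation of all $ww'$ with $w,w'\in W_k$. Let
$Y_{k+1}$ be a $\delta_k$-refinement of $Y_k$ with prefix $P_k$. The prefix and the
conditioning multiply the expectation in the definition of spreading by at most
$2\|M_{P_k}\|^{3/2}$. So $Y_{k+1}$ is spreading on $K_k$ if $N$ is large. Apply Proposition
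\ref{prop:res} with $W_k$, $Y_{k+1}$ and $\delta_k/2$. For almost every $E\in K_k$ we get a
word whose matrix is elliptic of infinite order. Finitely many of these words serve a
compact set $K_{k+1}\subseteq K_k$ of the required measure. Together with $Y_{k+1}$ they
form $W_{k+1}$. A spreading set generates an unbounded semigroup, so $W_{k+1}$ is dense on
$K_{k+1}$ by the second observation.

Conditions (T1) and (T2) hold by construction. The minimal length in $W_k$ tends to
infinity, so the choice of $P_k$ gives (T3). Thus $X$ is strictly ergodic. Periodic
repetition of a word with elliptic matrix has bounded solutions. Hence
$\bigcap_kK_k\subseteq\Sigma$ by Lemma \ref{lem:limit}.

Finally, suppose that the potential of some $x\in X$ is periodic. It is not constant, since
$M_a$ and $M_b$ do not commute. So it has a least period $T>0$, and a patch of length $T$
determines its position modulo $T$. Let $k$ be large and $y,y'\in Y_k$. Since $yy$ and $yy'$
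occur in $x$, the patch of $y$ has length in $T\Z$, and $y'$ starts at the same position
modulo $T$ as $y$. So all $M_y$, $y\in Y_k$, are powers of one matrix. They are then bounded
or have a common real eigenvector. Either case contradicts spreading; in the second case
the product of the expectations for the two signs is at least $1$.
\end{proof}

\begin{remark}
In the discrete model the hypothesis only says $a\neq b$. In the continuum, let the piece
of $a$ be zero and that of $b$ a nonzero positive measure. The matrices do not commute at
$z=0$, and $K$ may be any compact subset of $[0,\infty)$. This includes Kronig--Penney
models. If the second piece is atomless and not a multiple of Lebesgue measure, then by
\cite[Proposition 8.2]{LSS} all hypotheses of \cite[Theorem 8.1]{LSS} hold except
uniformity. By \cite[Sections 5--7]{LSS}, the transfer matrices are in fact non-uniform for
almost every $E\in\Sigma$.
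\end{remark}

\appendix
\section{Approximation by words and images of product sets}

We prove the two lemmas used in Section \ref{sec:res}. The first is a weak form of the
Solovay--Kitaev theorem (see \cite{DN}) for semigroups, where inverses are not available.

\begin{lemma}\label{lem:SK}
Let $W$ be dense at $E_0$. There are $C$ and a neighborhood $V$ of $E_0$ such that, for
$E\in V$, $g\in\SL$ and $0<\eps<1$, some $w\in W^*$ satisfies
\[\|M_w(E)g-1\|<\eps,\qquad|w|\leq C(\log\|g\|+\eps^{-1/100}).\]
\end{lemma}

\begin{proof}
Let $\eta$ be a small absolute constant. Fix finitely many words whose matrices are
$\eta^2$-dense in $\{\|g\|\leq10\}$ for all $E$ in a neighborhood $V$ of $E_0$. By a product
we mean a matrix $M_w(E)$, $w\in W^*$, and by its length we mean $|w|$. A matrix of norm at
least $4$ can be multiplied, on either side, by one of the fixed products so that its norm
is halved. So any $g$ can be brought within $O(\eta^2)$ of any matrix of norm at most $2$,
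using a product of length $C(1+\log\|g\|)$. We call this \emph{adjusting}. In particular,
we may assume $g=1+O(\eta^2)$.

A \emph{pair} consists of two products $B$ and $hB$ with $h$ near $1$. Its size is
$|\log h|$. Adjusting $B$ on the right does not change $h$. There is a pair of size
$\eps_0\asymp\eta$. Given a pair of size $\eps_j$, adjust $B$ to lie near $\exp(\eta H)$,
where $|H|=1$ and $|[H,\log h]|\asymp\eps_j$. The products $B\cdot hB$ and $hB\cdot B$ have
the ratio $hBh^{-1}B^{-1}$, so they form a pair of size $\eps_{j+1}\asymp\eta\eps_j$. The
implied constants are absolute. The $j$th pair has length at most $C2^j$.

Consider a list of pairs $(B_i,h_iB_i)$, a product $B_0$, and $e_i\in\{0,1\}$. Then
\[B_0\,h_1^{e_1}B_1\cdots h_m^{e_m}B_m=\tilde h_1^{e_1}\cdots\tilde h_m^{e_m}\,B_0\cdots B_m,
\qquad\tilde h_i=(B_0\cdots B_{i-1})h_i(B_0\cdots B_{i-1})^{-1}.\]
By adjusting the $B_i$ in turn, we can prescribe all partial products up to $O(\eta^2)$,
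among matrices of norm at most $2$. We take the last one near $1$. Exchanging the members of
a pair inverts its ratio.

Since the adjoint representation is irreducible, there are $c>0$ and a finite set
$\mathcal G$ of matrices of norm at most $2$ with
$\max_{k\in\mathcal G}|\langle\Ad_kX,X'\rangle|\geq c|X||X'|$ for all $X,X'$ in the Lie
algebra. A \emph{round} of order $j$ is a list of copies of the $j$th pair, one for each
prescribed partial product in $\mathcal G$ and each order of the two members. Suppose a
matrix has distance between $C'\eps_j$ and $C'\eps_0$ from $1$, with $C'$ a large absolute
constant. Then multiplication by one of the $\tilde h_i^{-1}$ of this round reduces the
distance by at least $c'\eps_j$.

We use $O(1/\eta)$ rounds of each order $j=0,\dots,J$. Choosing the $e_i$ greedily, we
bring $\tilde h_1^{e_1}\cdots\tilde h_m^{e_m}$ within $O(\eps_J)$ of
$(B_0\cdots B_mg)^{-1}$. The total length is at most $C2^J$. Since
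$\eps_J\leq(C''\eta)^J$ with $C''$ absolute, the assertion follows if $\eta$ is small.
\end{proof}

\begin{lemma}\label{lem:image}
Let $\mu,\nu$ be regular measures on $[0,1]$. Let $F\in C^2([0,1]\times[0,2])$ satisfy
$c_2\leq|\partial_iF|\leq C_2$ and $|\partial_i\partial_jF|\leq c_2/10$ for $i,j=1,2$. For
$1\leq\sigma\leq2$, let $F_\sigma$ be within $n^{-36}$ of $(x,y)\mapsto F(x,\sigma y)$ in
$C^1([0,1]^2)$. If $n\geq n_0$, then for some $\sigma$ the $2^{-n}$-neighborhood of
$F_\sigma(\spt\mu\times\spt\nu)$ has measure at least $c$. Here $n_0$ and $c>0$ depend only
on $c_2$, $C_2$ and the regularity constants.
\end{lemma}

\begin{proof}
Let $m_\sigma$ be the image of $\mu\times\nu$ under $F_\sigma$. Take a nonnegative
$\phi\in C_c^\infty(-1,1)$ with integral $1$, and put $\phi_S=S\phi(S\,\cdot)$ and
$\psi_S=\phi_{2S}-\phi_S$. Fix $j\geq0$ and let $S=\min\{n^{12},2^{j/4}\}$. We claim that
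\begin{equation}\label{eq:LP}
\Ex_\sigma\|\psi_{2^j}*m_\sigma\|_1\leq CS^{-1/6},
\end{equation}
where $\Ex_\sigma$ is the average over $[1,2]\cap n^{-36}\Z$.

Decompose $\mu$ and $\nu$ at the scale $r=S2^{-j}$. By convexity it suffices to treat the
product of two components, supported in a square of side $r$ that contains a point
$(x_0,y_0)\in[0,1]^2$. There $F_\sigma$ equals
$\mathrm{const}+\alpha x+\beta y+O(r^2+rn^{-36})$, where
$\alpha=\partial_1F(x_0,\sigma y_0)$ and $\beta=\sigma\partial_2F(x_0,\sigma y_0)$. Dropping
the error changes the norm in \eqref{eq:LP} by at most $C2^j(r^2+rn^{-36})\leq C/S$. Note
that $\partial_\sigma\log|\beta/\alpha|\geq\frac12-\frac15$.

Rescale the two components by $1/r$ to measures $\mu',\nu'$ on $[0,1]$. They give mass at
most $C|J|^{2/3}$ to intervals $J$. So, by Plancherel's theorem,
$\int_{-T}^T(|\hat\mu'|^2+|\hat\nu'|^2)\leq CT^{1/3}$ for $T\geq1$. Let $f_\sigma$ be the
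convolution of $\psi_S$ with the image of $\mu'\times\nu'$ under $\alpha x+\beta y$. It has
bounded support, so $\|f_\sigma\|_1\leq C\|f_\sigma\|_2$. Use $\alpha$ times the frequency,
and $\beta/\alpha$, as new variables, and integrate over the latter first. This gives
\[\int_1^2\|f_\sigma\|_2^2\,d\sigma\leq C\int\min\Bigl\{\frac{|\xi|}S,\frac S{|\xi|}\Bigr\}^2
|\hat\mu'(\xi)|^2(1+|\xi|)^{-2/3}\,d\xi\leq CS^{-1/3}.\]
Since $\|f_\sigma\|_2$ is Lipschitz in $\sigma$ with constant $CS^{3/2}$, replacing its
integral by its average $\Ex_\sigma$ costs at most $CS^{3/2}n^{-36}\leq C/S$. This proves
\eqref{eq:LP}.

The sum of the right sides of \eqref{eq:LP} over $j_0\leq j<n$ is at most
$C(2^{-j_0/24}+1/n)$. This is at most $1/2$ for a suitable fixed $j_0$ and $n\geq n_0$. So
$\|(\phi_{2^n}-\phi_{2^{j_0}})*m_\sigma\|_1\leq1/2$ for some $\sigma$. The function
$\phi_{2^{j_0}}*m_\sigma$ is bounded by $C2^{j_0}$, and its integral over the support of
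$\phi_{2^n}*m_\sigma$ is at least $1/2$. Hence this support has measure at least
$c2^{-j_0}$.
\end{proof}

\end{document}
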